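\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsfonts,amsthm}
\usepackage[a4paper,textwidth=13.5cm,centering]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem*{chernconjecture}{Chern conjecture}
\numberwithin{equation}{section}

\begin{document}
\title[Complete convex hypersurfaces and Bernstein theorems]
{Complete convex hypersurfaces and Bernstein theorems in centroaffine and
equiaffine geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a Euclidean complete centroaffine extremal hypersurface of elliptic
type is an ellipsoid centered at the origin, in every dimension $n\ge2$ and with
no curvature or growth assumption. This is one case of a sharp Bernstein theorem
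for the $L_p$ affine surface area, $p>0$: a complete noncompact convex hypersurface
that encloses the origin and is stationary for this functional exists if and only
if $p\le3n-1-\sqrt{8n(n-1)}$. For surfaces the critical exponent is $p=1$, and the
borderline case gives an affine version of the theorems of Cohn-Vossen and Huber.
If the affine mean curvature of a Euclidean complete noncompact convex surface has
integrable negative part, then the surface is conformally the plane and its total
affine mean curvature is nonpositive, vanishing only for elliptic paraboloids. Thus
the conclusion of the Chern conjecture holds when the affine mean curvature is
merely nonnegative. This last statement fails in every dimension $n\ge3$.
\end{abstract}

\maketitle

\section{Introduction}\label{sect:1}

By Bernstein's theorem \cite{Ber15}, planes are the only entire minimal graphs in
$\mathbb R^3$. The same rigidity holds for graphs over $\mathbb R^n$ exactly when
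$n\le7$; see \cite{Sim68,BDGG69}. In equiaffine geometry the part of minimal
hypersurfaces is played by affine maximal hypersurfaces, whose affine mean curvature
$L_1$ vanishes. The corresponding question, raised by Chern \cite{Che79} for entire
graphs, is usually stated as follows.

\begin{chernconjecture}
Elliptic paraboloids are the only Euclidean complete, locally strongly convex
surfaces in $\mathbb R^3$ with $L_1=0$.
\end{chernconjecture}

This was proved by Trudinger--Wang \cite{TW00}, and other proofs for entire graphs
are due to Li--Jia \cite{LJ09} and Wang--Zhou \cite{WZ23}. Calabi's variant
\cite{Cal82}, in which the Blaschke metric is assumed complete, was settled in
\cite{LJ01,TW02}. Two recent preprints of OpenAI \cite{OA26a,OA26b} extend the
Euclidean complete theorem to $3\le n\le9$ and give a counterexample for $n=10$.

The centroaffine version of the problem goes back to Wang \cite{Wan94} and
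Li--Li--Simon \cite{LLS04}. A locally strongly convex centroaffine hypersurface is
\emph{elliptic} if the origin lies on its convex side, and \emph{hyperbolic}
otherwise. It is \emph{centroaffine extremal} if it is stationary for the area of
its centroaffine metric $h$. Equivalently, $\Delta_h\log\psi=0$, where $\psi$ is the
Tchebychev function. Here the recent answers have been negative.
Lei--Xu--Zhao \cite{LXZ25} and Sun--Xing--Xu \cite{SXX26a} answered the five
Bernstein problems of \cite{LLS04} by constructing complete examples, and
Xing--Sun--Xu \cite{XSX26} disproved the centroaffine Bernstein conjecture of
\cite{LLS04} for hyperbolic hypersurfaces with nonnegative Ricci curvature. The
rigidity theorems in \cite{Wan94,LW95,LLS04} require either compactness, or
completeness of $h$ together with further geometric conditions.

These works leave aside the direct analogue of Chern's question for elliptic
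hypersurfaces, in which only Euclidean completeness is assumed. We show that it has
an affirmative answer in every dimension, and that one half of the equation suffices.

\begin{theorem}\label{thm:1.1}
Let $F:M^n\to\mathbb R^{n+1}$ $(n\ge2)$ be a Euclidean complete elliptic
centroaffine hypersurface with $\Delta_h\log\psi\ge0$. Then $F(M^n)$ is an
ellipsoid centered at the origin. In particular, these ellipsoids are the only
Euclidean complete centroaffine extremal hypersurfaces of elliptic type.
\end{theorem}

\begin{remark}\label{rem:1.1}
The statement is false for hyperbolic hypersurfaces \cite{Wan94,XSX26}, and it is
false if Euclidean completeness is replaced by completeness of $h$
\cite{LXZ25,SXX26a}. The inequality cannot be reversed, since
$\Delta_h\log\psi<0$ on the paraboloid $x_{n+1}=\frac12|x|^2-1$.
\end{remark}

The centroaffine method also applies to the classical equiaffine problem. Let $G$,
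$dA$ and $J\ge0$ denote the Blaschke metric, its area element and the Pick invariant
of a locally strongly convex surface. On an ovaloid, the Gauss--Bonnet theorem gives
$\int(L_1+J)\,dA=4\pi$. Hence $\int L_1\,dA\le4\pi$, with equality only for
ellipsoids \cite{Bla23}. Our second theorem is the noncompact counterpart. We write
$a^\pm=\max\{\pm a,0\}$.

\begin{theorem}\label{thm:1.2}
Let $F:M^2\to\mathbb R^3$ be a Euclidean complete, noncompact, locally strongly
convex surface with $\int_ML_1^-\,dA<\infty$. Then $(M,G)$ is conformally equivalent
to $\mathbb C$, both $L_1$ and $J$ are integrable, and
\begin{equation}\label{eqn:1.1}
\int_ML_1\,dA=-\int_MJ\,dA\le0.
\end{equation}
These integrals vanish if and only if $F(M)$ is an elliptic paraboloid.
\end{theorem}

Since affine completeness implies Euclidean completeness \cite{TW02}, we obtain the
following strengthening of the Chern and Calabi conjectures.

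\begin{corollary}\label{cor:1.1}
A Euclidean complete or affine complete locally strongly convex surface in
$\mathbb R^3$ with $L_1\ge0$ is an ovaloid or an elliptic paraboloid.
\end{corollary}

\begin{remark}\label{rem:1.2}
Theorem \ref{thm:1.2} resembles the theorems of Cohn-Vossen \cite{CV35} and Huber
\cite{Hub57}. If $G$ is complete, its assertion on the conformal type follows from
Huber's theorem, because $G$ has Gauss curvature $J+L_1$. Here, however, $G$ is not
assumed complete. The proof uses neither Monge--Amp\`ere regularity theory nor a
rescaling argument, and so it also gives a short proof of the Chern conjecture.
\end{remark}

The two theorems belong to one family. For $p>0$, the $L_p$ affine surface area
\cite{Lut96,Hug96} of an elliptic centroaffine hypersurface is
\begin{equation}\label{eqn:1.2}
\Omega_p=\int\psi^{\frac{p}{n+1+p}}\,dV,
\end{equation}
where $dV$ is $n+1$ times the volume element of the cone over the hypersurface.
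It is the equiaffine area for $p=1$ and the centroaffine area for $p=n+1$. Let $H_p$
be its first variation in the outward radial direction, given by \eqref{eqn:2.5}
below, and call the hypersurface \emph{$p$-extremal} if $H_p=0$. The function $H_1$
is a positive multiple of $L_1$, and $H_{n+1}=\frac14\Delta_h\log\psi$. Set
\begin{equation}\label{eqn:1.3}
p_n=3n-1-\sqrt{8n(n-1)}.
\end{equation}
Then $p_2=1$, while $1<p_n<n+1$ for $n\ge3$.

\begin{theorem}\label{thm:1.3}
Let $n\ge2$ and $p>0$.
\begin{enumerate}
\item[$(1)$] If $p>p_n$, then every Euclidean complete elliptic centroaffine
hypersurface in $\mathbb R^{n+1}$ with $H_p\ge0$ is compact.
\item[$(2)$] If $p\le p_n$, then there is a smooth, rotationally symmetric entire
graph over $\mathbb R^n$ which is an elliptic $p$-extremal hypersurface.
\item[$(3)$] If $1<p\le p_n$, then this graph has $L_1>0$ everywhere.
\end{enumerate}
\end{theorem}

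Thus the Chern conjecture sits exactly at the critical exponent, and by (3) the
Euclidean complete case of Corollary \ref{cor:1.1} fails in every dimension $n\ge3$.
We also obtain the full list of admissible exponents.

\begin{corollary}\label{cor:1.2}
For $n\ge2$ and $p>0$, a Euclidean complete elliptic $p$-extremal hypersurface in
$\mathbb R^{n+1}$ exists if and only if $p\le p_n$ or $p=n+1$.
\end{corollary}

The rigidity proofs rest on two facts. The coordinates of the position vector and of
the conormal are eigenfunctions of two mutually dual weighted Laplacians; these
operators were used for convex bodies by Milman \cite{Mil21}. On an unbounded convex
set, one coordinate of the first kind is proper and one of the second kind is
positive. Two further ideas have close precedents. For the equation $L_1=0$, test
functions depending on a linear height and a quadratic inequality for logarithmic
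derivatives occur in \cite{OA26a}. The last step in the proof of Theorem
\ref{thm:1.2} adapts an integral curvature estimate of Sun--Xing--Xu \cite{SXX26b}.

We do not know whether the graphs in Theorem \ref{thm:1.3} are unique up to linear
maps when $p=p_n$ and $n\ge3$. Our arguments use the elliptic type essentially, and
they do not address the hyperbolic question raised in \cite{XSX26}.

The paper is arranged as follows. Section \ref{sect:2} collects the local formulas
and introduces the two coordinate functions. Section \ref{sect:3} treats $p\ge n+1$
and proves Theorem \ref{thm:1.1}. Section \ref{sect:4} treats $p_n\le p<n+1$ and
proves Theorem \ref{thm:1.2}. In Section \ref{sect:5} we construct the entire graphs
and finish the proofs of Theorem \ref{thm:1.3} and Corollary \ref{cor:1.2}.

\section{Preliminaries}\label{sect:2}

All hypersurfaces are smooth and connected, $n\ge2$, and $N=n+1$. We refer to
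\cite{LLS04,LSZH15} for the background in affine differential geometry.

\subsection{Local theory of elliptic centroaffine hypersurfaces}\label{sect:2.1}~

\vskip1mm
Let $F:M^n\to\mathbb R^N$ be an elliptic centroaffine hypersurface. In local
coordinates, its induced connection $\bar\nabla$ and its positive definite
centroaffine metric $h$ are defined by
\begin{equation}\label{eqn:2.1}
F_{ij}=F_*(\bar\nabla_{\partial_i}\partial_j)-h_{ij}F.
\end{equation}
Unless stated otherwise, $\nabla$, $\Delta$ and $|\cdot|$ refer to $h$. Let
$K=\bar\nabla-\nabla$ be the difference tensor, and let $dV$ be the density
$|[F_1,\ldots,F_n,F]|$. The Tchebychev function $\psi$ and its logarithm $f$ satisfy
\begin{equation}\label{eqn:2.2}
\psi=(dV_h/dV)^2,\ \ f=\log\psi,\ \ \operatorname{tr}_hK=-\tfrac12\nabla f.
\end{equation}
The conormal $\nu:M\to(\mathbb R^N)^*$ is determined by $\langle\nu,F\rangle=1$ and
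$\langle\nu,F_i\rangle=0$. Differentiation gives $\langle\nu_i,F\rangle=0$ and
$\langle\nu_i,F_j\rangle=h_{ij}$. Therefore
$\operatorname{Hess}F=dF\circ K-hF$ and
$\operatorname{Hess}\nu=-d\nu\circ K-h\nu$. Taking traces, we find
\begin{equation}\label{eqn:2.3}
\Delta F+\tfrac12\langle\nabla f,\nabla F\rangle+nF=0,\ \
\Delta\nu-\tfrac12\langle\nabla f,\nabla\nu\rangle+n\nu=0.
\end{equation}

For $p>0$, put
\begin{equation}\label{eqn:2.4}
\theta=\tfrac p{N+p},\ \ \gamma=1-2\theta=\tfrac{N-p}{N+p},
\end{equation}
and define
\begin{equation}\label{eqn:2.5}
H_p=\theta(1-\theta)\bigl(\Delta f-\tfrac\gamma2|\nabla f|^2\bigr)+\gamma N.
\end{equation}

\begin{lemma}\label{lem:2.1}
For $\varphi\in C_c^\infty(M)$, the variation $F_s=(1+s\varphi)F$ satisfies
\begin{equation}\label{eqn:2.6}
\left.\tfrac d{ds}\right|_{s=0}\Omega_p(F_s)=\int_M\varphi H_p\,\psi^\theta\,dV.
\end{equation}
\end{lemma}

\begin{proof}
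At $s=0$, the derivative of $dV$ is $N\varphi\,dV$. By \eqref{eqn:2.1}, that of $h$
is $-\operatorname{Hess}_{\bar\nabla}\varphi$, whose trace is
$-\Delta\varphi-\frac12\langle\nabla f,\nabla\varphi\rangle$. Since
$\psi^\theta dV=(dV_h)^{2\theta}(dV)^\gamma=e^{-\gamma f/2}dV_h$, the left side of
\eqref{eqn:2.6} equals
\[
\int_M\Bigl(\gamma N\varphi-\theta\Delta\varphi
-\tfrac\theta2\langle\nabla f,\nabla\varphi\rangle\Bigr)e^{-\gamma f/2}\,dV_h.
\]
Two integrations by parts, with $(1+\gamma)/2=1-\theta$, give the result.
\end{proof}

Set $\rho=\psi^{-1/(n+2)}$. The Blaschke metric is $G=\rho h$, the Blaschke conormal
is $\nu^B=-\rho\nu$, and $\Delta_G\nu^B=-nL_1\nu^B$. We insert \eqref{eqn:2.3} into
the conformal change formula
$\rho\Delta_G=\Delta+\frac{n-2}2\langle\nabla\log\rho,\nabla\cdot\rangle$. The terms
containing $\nabla\nu$ cancel, and what remains is
\begin{equation}\label{eqn:2.7}
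n\rho L_1=n+\tfrac1{n+2}\bigl(\Delta f-\tfrac n{2(n+2)}|\nabla f|^2\bigr),
\ \ \text{that is,}\ \ H_1=\tfrac{nN}{n+2}\,\rho L_1.
\end{equation}

\subsection{Complete convex hypersurfaces}\label{sect:2.2}~

\vskip1mm
By the theorem of van Heijenoort and Sacksteder \cite{vH52,Sac60}, a Euclidean
complete locally strongly convex hypersurface of dimension $n\ge2$ is embedded as the
boundary of a closed convex set $\mathcal B$ with interior points, and is
homeomorphic to $S^n$ or $\mathbb R^n$. It is an elliptic centroaffine hypersurface
precisely when the origin is interior to $\mathcal B$. In that case
$\langle\nu(x),\cdot\rangle\le1$ on $\mathcal B$ for every $x\in M$.

Suppose in addition that $M$ is noncompact. Then $\mathcal B$ has a \emph{recession
direction}, that is, a vector $e\ne0$ with $\mathcal B+\mathbb R_+e\subset\mathcal B$.
Fix such an $e$ and a point $x_0\in M$, and set
\begin{equation}\label{eqn:2.8}
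X=-\langle\nu(x_0),F\rangle,\ \ Y=-\langle\nu,e\rangle.
\end{equation}

\begin{lemma}\label{lem:2.2}
We have $Y>0$ and $X\ge-1$, and each set $\{X\le R\}$ is compact. Moreover,
\begin{equation}\label{eqn:2.9}
\Delta X+\tfrac12\langle\nabla f,\nabla X\rangle+nX=0,\ \
\Delta Y-\tfrac12\langle\nabla f,\nabla Y\rangle+nY=0.
\end{equation}
\end{lemma}

\begin{proof}
The inequality $\langle\nu,\cdot\rangle\le1$ on $\mathcal B$ gives $X\ge-1$ and
$Y\ge0$. If $Y(x)=0$, then the ray $F(x)+\mathbb R_+e$ lies in $\mathcal B$ and in a
supporting hyperplane, hence in $F(M)$. This contradicts strong convexity. Thus
$\langle\nu(x_0),e'\rangle<0$ for every recession direction $e'$. It follows that the
closed convex set $\mathcal B\cap\{-\nu(x_0)\le R\}$ contains no ray, so it is
compact. Finally, \eqref{eqn:2.9} follows from \eqref{eqn:2.3}.
\end{proof}

For $R\ge2$, we shall use the cutoff functions
\begin{equation}\label{eqn:2.10}
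\eta_R=(1-X/R)^+.
\end{equation}
They are Lipschitz with compact support, satisfy $0\le\eta_R\le\frac32$, and tend to
$1$ locally uniformly as $R\to\infty$. On $\{X<R\}$ we have
$\nabla X=-R\nabla\eta_R$. Below, $C$ denotes constants independent of $R$.

\section{The centroaffine Bernstein theorem}\label{sect:3}

\subsection{A Liouville property of unbounded convex sets}\label{sect:3.1}~

\vskip1mm
The operator $\mathcal L=\Delta+\frac12\langle\nabla f,\nabla\cdot\rangle$ is
symmetric with respect to the measure $d\mu=\psi^{1/2}dV_h$. The following lemma
involves no condition on $H_p$.

\begin{lemma}\label{lem:3.1}
On a noncompact Euclidean complete elliptic centroaffine hypersurface, every smooth
positive function $w$ with $\mathcal Lw\le0$ is constant.
\end{lemma}

\begin{proof}
By \eqref{eqn:2.9}, $\mathcal LX=-nX$. Since $\{X\le0\}$ is compact,
\begin{equation}\label{eqn:3.1}
R\int_M|\nabla\eta_R|^2d\mu=-\int_M\langle\nabla\eta_R,\nabla X\rangle\,d\mu
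=-n\int_M\eta_RX\,d\mu\le C.
\end{equation}
Multiply the inequality $|\nabla\log w|^2\le-\mathcal L\log w$ by $\eta_R^2$ and
integrate. The Cauchy--Schwarz inequality and \eqref{eqn:3.1} give
\[
\int_M\eta_R^2|\nabla\log w|^2d\mu\le4\int_M|\nabla\eta_R|^2d\mu\le\tfrac{4C}R.
\]
Letting $R\to\infty$, we conclude that $w$ is constant.
\end{proof}

\begin{proposition}\label{pro:3.1}
If $p\ge N$, then every Euclidean complete elliptic centroaffine hypersurface with
$H_p\ge0$ is compact.
\end{proposition}

\begin{proof}
Suppose that $M$ is noncompact, and let $w=\psi^{\theta-1}$. By \eqref{eqn:2.5},
\[
\theta\mathcal Lw=\theta(\theta-1)\bigl(\Delta f-\tfrac\gamma2|\nabla f|^2\bigr)w
=(\gamma N-H_p)w\le0,
\]
because $\gamma\le0$. Lemma \ref{lem:3.1} shows that $f$ is constant. Then
\eqref{eqn:2.9} becomes $\mathcal LY=-nY<0$. A second application of Lemma
\ref{lem:3.1} shows that $Y$ is constant, which contradicts $\mathcal LY<0$.
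\end{proof}

\subsection{Completion of the proof of Theorem \ref{thm:1.1}}\label{sect:3.2}~

\vskip1mm
Since $H_N=\frac14\Delta f\ge0$, Proposition \ref{pro:3.1} shows that $M$ is compact.
The subharmonic function $f$ is therefore constant, and so $F$ is a proper affine
hypersphere centered at the origin. By the Blaschke--Deicke theorem
\cite{Bla23,Dei53}, a compact proper affine hypersphere is an ellipsoid with the same
center.\qed

\section{The critical exponent and the total affine mean curvature}\label{sect:4}

\subsection{Parabolicity of the centroaffine metric}\label{sect:4.1}~

\vskip1mm
In this subsection, $F$ is a noncompact Euclidean complete elliptic centroaffine
hypersurface, $p_n\le p<N$, and all integrals are taken over $M$ with respect to
$dV_h$. Since $\gamma>0$, we may set
\begin{equation}\label{eqn:4.1}
\beta=\tfrac1{8\gamma},\ \ \delta=n-\tfrac{(N+p)^2}{8p},\ \
Q=\tfrac{\beta}{\theta(1-\theta)}H_p.
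\end{equation}
The roots of $(N+p)^2=8np$ are $p_n$ and $N^2/p_n>N$. Hence $\delta\ge0$, with
equality only for $p=p_n$. As $\theta(1-\theta)=pN/(N+p)^2$, formula \eqref{eqn:2.5}
reads
\begin{equation}\label{eqn:4.2}
\beta\Delta f=\tfrac1{16}|\nabla f|^2-n+\delta+Q.
\end{equation}
Combining \eqref{eqn:4.2} with \eqref{eqn:2.9}, we obtain the two basic identities
\begin{align}
\Delta(\log X-\beta f)&=-|\nabla\log X+\tfrac14\nabla f|^2-\delta-Q
\ \ \text{on }\{X>0\},\label{eqn:4.3}\\
\Delta(\log Y-\beta f)&=-|\nabla\log Y-\tfrac14\nabla f|^2-\delta-Q
\ \ \text{on }M.\label{eqn:4.4}
\end{align}
The first will produce good cutoff functions, which we then use in the second.

\begin{proposition}\label{pro:4.1}
Suppose that $\int Q^-<\infty$. Then $Q$ is integrable, and $(M,h)$ has finite volume
if $\delta>0$. Moreover, there are compactly supported Lipschitz functions $\chi_m$
such that
\begin{equation}\label{eqn:4.5}
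0\le\chi_m\le1,\ \ \chi_m\to1\ \text{locally uniformly},\ \
\int|\nabla\chi_m|^2\to0.
\end{equation}
\end{proposition}

\begin{proof}
Write $\eta=\eta_R$. Multiplying the first equation of \eqref{eqn:2.9} by $2\eta/R$
and integrating, we get
\begin{equation}\label{eqn:4.6}
\int\eta\langle\nabla\eta,\nabla f\rangle
=2\int|\nabla\eta|^2+\tfrac{2n}R\int\eta X\ge2\int|\nabla\eta|^2-C.
\end{equation}
Choose a smooth positive function $Z$ on $M$ with $Z=X$ on $\{X\ge1\}$. Then
\eqref{eqn:4.3} holds on all of $M$ with $Z$ in place of $X$, up to a smooth
compactly supported error. Multiplying it by $\eta^2$ and discarding the square, we
find
\begin{equation}\label{eqn:4.7}
\int\eta^2(\delta+Q)\le C+2\int\eta\langle\nabla\eta,\nabla\log Z\rangle
-2\beta\int\eta\langle\nabla\eta,\nabla f\rangle.
\end{equation}
The function $\eta\langle\nabla\eta,\nabla\log Z\rangle$ is nonpositive on
$\{X\ge1\}$ and uniformly bounded on the compact set $\{X\le1\}$. Thus
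\eqref{eqn:4.6}, \eqref{eqn:4.7} and the integrability of $Q^-$ imply
\begin{equation}\label{eqn:4.8}
\int\eta_R^2(\delta+Q^+)+4\beta\int|\nabla\eta_R|^2\le C.
\end{equation}
The first two assertions follow from Fatou's lemma. For the last one, set
\[
\chi_m=\tfrac1m\sum_{j=1}^m\min\{1,2\eta_{2^j}\}.
\]
The $j$th summand equals $1$ on $\{X\le2^{j-1}\}$ and $0$ on $\{X\ge2^j\}$. Hence
$\chi_m\to1$ locally uniformly, and the gradients of the summands are mutually
orthogonal in $L^2$. By \eqref{eqn:4.8}, $\int|\nabla\chi_m|^2\le C/m$.
\end{proof}

\begin{proposition}\label{pro:4.2}
Suppose that $\int Q^-<\infty$, and that either $p_n<p<N$ or $(n,p)=(2,1)$. Then
$W=\nabla\log Y-\frac14\nabla f$ is square integrable, and
\begin{equation}\label{eqn:4.9}
\int\bigl(|W|^2+\delta+Q\bigr)=0.
\end{equation}
In particular, $H_p$ is negative somewhere if $p_n<p<N$.
\end{proposition}

\begin{proof}
We first show that $W_0=(\frac14-\beta)\nabla f$ is square integrable. If
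$(n,p)=(2,1)$, then $\beta=\frac14$ and $W_0=0$. Otherwise $\delta>0$, so the volume
is finite, and \eqref{eqn:4.2} gives
\[
\tfrac1{16}\int\chi_m^2|\nabla f|^2
=\int\chi_m^2(n-\delta-Q)-2\beta\int\chi_m\langle\nabla\chi_m,\nabla f\rangle.
\]
By Proposition \ref{pro:4.1} and the Cauchy--Schwarz inequality, the left side stays
bounded as $m\to\infty$. Thus $\nabla f\in L^2$.

Next, multiplying \eqref{eqn:4.4} by $\chi_m^2$ yields
\begin{equation}\label{eqn:4.10}
\int\chi_m^2\bigl(|W|^2+\delta+Q\bigr)
=2\int\chi_m\langle\nabla\chi_m,W+W_0\rangle.
\end{equation}
The same argument shows that $W\in L^2$. By \eqref{eqn:4.5}, the right side of
\eqref{eqn:4.10} then tends to zero, and dominated convergence gives
\eqref{eqn:4.9}. If $\delta>0$, this identity is incompatible with $Q\ge0$.
\end{proof}

\subsection{Completion of the proof of Theorem \ref{thm:1.2}}\label{sect:4.2}~

\vskip1mm
Place the origin in the interior of $\mathcal B$, and take $n=2$ and $p=1$. Then
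$\beta=\frac14$ and $\delta=0$. By \eqref{eqn:2.7}, $Q=2\rho L_1$, and so
$Q\,dV_h=2L_1\,dA$. Hence Propositions \ref{pro:4.1} and \ref{pro:4.2} apply. The
Dirichlet integral is conformally invariant in dimension two, so in this subsection
gradients, norms and Hessians may and will refer to $G$. We proceed in three steps.

\smallskip
\emph{{\bf Step 1}: The conformal type and the sign of the total affine mean
curvature.}

\smallskip
By Proposition \ref{pro:4.1}, $L_1$ is integrable, and \eqref{eqn:4.5} says that
$(M,G)$ is parabolic. Since $M$ is homeomorphic to $\mathbb R^2$, it is conformally
equivalent to $\mathbb C$. Set
$U=\log\langle\nu^B,e\rangle=\log Y-\frac14f$. Then \eqref{eqn:4.9} becomes
\begin{equation}\label{eqn:4.11}
\int_M|\nabla U|^2\,dA=-2\int_ML_1\,dA<\infty.
\end{equation}

\smallskip
\emph{{\bf Step 2}: The total Gauss curvature of $G$ vanishes.}

\smallskip
Let $\xi$ and $K^B$ be the Blaschke normal and the Blaschke difference tensor. Thus
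$\operatorname{Hess}F=dF\circ K^B+G\xi$ and $|K^B|^2=2J$. The standard relations
$\langle\nu^B,\xi\rangle=1$, $\langle\nu^B_i,\xi\rangle=0$ and
$\langle\nu^B_i,F_j\rangle=-G_{ij}$ give the decomposition
\begin{equation}\label{eqn:4.12}
e=\exp(U)\,\bigl(\xi-F_*\nabla U\bigr).
\end{equation}
Choose a linear function $\ell\ne0$ on $\mathbb R^3$ with $\ell(e)=0$, and set
$w=\ell\circ F$. Since $e$ is nowhere tangent to $F(M)$, the function $w$ has no
critical point. By \eqref{eqn:4.12}, $\ell(\xi)=\langle\nabla U,\nabla w\rangle$, and
therefore
\[
\operatorname{Hess}w=dw\circ K^B+\langle\nabla U,\nabla w\rangle G.
\]
Extend $E_1=\nabla w/|\nabla w|$ to a global oriented orthonormal frame
$\{E_1,E_2\}$. Its connection form
$\omega=\operatorname{Hess}w(\cdot,E_2)/|\nabla w|$ satisfies
\[
|\omega|\le\sqrt2\,\bigl(\sqrt J+|\nabla U|\bigr),\ \ d\omega=-(J+L_1)\,dA,
\]
where the second formula uses the affine theorema egregium. Stokes' theorem for
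$\chi_m^2\omega$ now gives
\begin{equation}\label{eqn:4.13}
\Bigl|\int_M\chi_m^2(J+L_1)\,dA\Bigr|
\le2\sqrt2\int_M\chi_m|\nabla\chi_m|\bigl(\sqrt J+|\nabla U|\bigr)\,dA.
\end{equation}
Since $L_1$ and $|\nabla U|^2$ are integrable, the Cauchy--Schwarz inequality bounds
$\int\chi_m^2J\,dA$ independently of $m$. Thus $J$ is integrable, and the right side
of \eqref{eqn:4.13} tends to zero. This proves \eqref{eqn:1.1}.

\smallskip
\emph{{\bf Step 3}: The case of equality.}

\smallskip
If the integrals in \eqref{eqn:1.1} vanish, then $J=0$, and $F(M)$ is a quadric by
the Pick--Berwald theorem. By \eqref{eqn:4.11} and \eqref{eqn:4.12}, its Blaschke
normal is constant. It is therefore an elliptic paraboloid. Conversely, $L_1=J=0$ on
an elliptic paraboloid.\qed

\section{Entire $p$-extremal graphs}\label{sect:5}

\subsection{Reduction to a planar system}\label{sect:5.1}~

\vskip1mm
Let $u$ be a function with positive definite Hessian and $P=x\cdot Du-u>0$. Its graph
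is an elliptic centroaffine hypersurface, with
\[
h_{ij}=u_{ij}/P,\ \ dV=P\,dx,\ \ \psi=P^{-n-2}\det D^2u.
\]
For $v=\psi^\theta$, formula \eqref{eqn:2.5} can be written as
\[
H_p\,v=(1-\theta)\bigl(\Delta v-\tfrac12\langle\nabla f,\nabla v\rangle+(N-p)v\bigr).
\]
Here $\Delta-\frac12\langle\nabla f,\nabla\cdot\rangle$ is the weighted Laplacian of
$h$ with respect to $dV$. Hence the graph is $p$-extremal if and only if
$\partial_i(P^2u^{ij}v_j)+(N-p)Pv=0$. When $u$ depends only on $r=|x|$, we have
$P=ru'-u$, and the equations become
\begin{equation}\label{eqn:5.1}
u''=v^{1+\frac Np}P^{n+2}\bigl(\tfrac r{u'}\bigr)^{n-1},\ \
\bigl(\tfrac{r^{n-1}P^2v'}{u''}\bigr)'+(N-p)r^{n-1}Pv=0.
\end{equation}

We denote by a dot the derivative in $\tau=\log r$, and introduce
\begin{equation}\label{eqn:5.2}
t=\tfrac{r^2u''}P,\ \ q=\tfrac{ru''}{u'},\ \ y=-\tfrac{rv'}{tv}.
\end{equation}
Then $\dot P=tP$, $\dot v=-tyv$, $u'=tP/(qr)$ and
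$\psi=t^nq^{1-n}r^{-2n}P^{-2}$, while $r^{n-1}P^2v'/u''=-r^nPvy$. Differentiating
the last three relations and using \eqref{eqn:5.1}, we obtain
\begin{equation}\label{eqn:5.3}
\begin{aligned}
\dot t&=t\Phi,\ \ \Phi=N+Nt-(n-1)q-\bigl(1+\tfrac Np\bigr)ty,\\
\dot q&=q(\Phi+t-1-q),\\
\dot y&=N-p-y(n+t-ty).
\end{aligned}
\end{equation}
Conversely, given a solution of \eqref{eqn:5.3} with $t,q>0$, choose $P>0$ with
$\dot P=tP$ and set $u=P(t/q-1)$. Then $u'=tP/(qr)$ and $u''=tP/r^2$, and
\eqref{eqn:5.1} holds.

Put $\sigma=N-ny$ and $I=\sigma(q-t)+ty-p$. Direct differentiation shows that
\[
\dot I=\bigl(t-n(q-t)-\tfrac Npty\bigr)I.
\]
Thus the surface $I=0$ is invariant. Where $\sigma>0$, it is the graph
$q=t+(p-ty)/\sigma$, and on it \eqref{eqn:5.3} reduces to the planar system
\begin{equation}\label{eqn:5.4}
\begin{aligned}
\dot t&=t\Phi,\ \
\Phi=N+2t-\bigl(1+\tfrac Np\bigr)ty-(n-1)\tfrac{p-ty}\sigma,\\
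\dot\sigma&=ty(\sigma-1)-n(\sigma-p),\ \ y=\tfrac{N-\sigma}n.
\end{aligned}
\end{equation}

The point $(t,\sigma)=(0,p)$ is a saddle with eigenvalues $2$ and $-n$, and $q=1$
there. Let $\Gamma$ be the branch of its unstable manifold on which $t>0$. Near the
saddle, $\Gamma$ is a smooth graph over the $t$-axis. After a translation of $\tau$,
integration of $\dot t=t\Phi$ gives $r^2=t\exp a(t)$ with $a$ smooth and $a(0)=0$.
Hence $t$, $q$ and $y$ are smooth functions of $r^2$, and $t=r^2+O(r^4)$. Taking
$P(0)=1$, we obtain a smooth solution of \eqref{eqn:5.1} near $x=0$ with
\begin{equation}\label{eqn:5.5}
u(0)=-1,\ \ D^2u(0)=\operatorname{id},\ \ v(0)=1,\ \ y(0)=\tfrac{N-p}n.
\end{equation}
We must show that it extends to $\mathbb R^n$ when $p\le p_n$.

\subsection{An invariant polygon}\label{sect:5.2}~

\vskip1mm
The following lemma settles the main case.

\begin{lemma}\label{lem:5.1}
If $1<p\le p_n$, then $\Gamma$ is defined for all $\tau\in\mathbb R$, and along it
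$0<t\le n$ and $0<y<1$.
\end{lemma}

\begin{proof}
The equation $\sqrt{2p}+\sqrt{p-1}=\sqrt n$ implies $(N+p)^2=8np$ and $p<N$, so its
solution is $p_n$. Our assumption thus means that $\sqrt{2p}+\sqrt{p-1}\le\sqrt n$.
Set
\[
d=\sqrt{\tfrac{p-1}n},\ \ b=\sqrt{\tfrac{2(p-1)}p}\in(0,\sqrt2),\ \
k=\tfrac Np,\ \ k_0=3+2b.
\]
Squaring the last inequality in two ways, we obtain
\begin{equation}\label{eqn:5.6}
n(1-2d-d^2)\ge2,\ \ k\ge k_0.
\end{equation}
In particular, $d<\sqrt2-1$ and $d^2<\frac7{40}$.

In the coordinates $\alpha=(\sigma-p)/(p-1)$ and $\lambda=t/n$, we have
$y=1-d^2(1+\alpha)$, and \eqref{eqn:5.4} becomes
\begin{equation}\label{eqn:5.7}
\dot\alpha=n\bigl(\lambda y(1+\alpha)-\alpha\bigr),\ \
\dot\lambda=\lambda\Phi,\ \ \Phi=(1-\lambda)\Phi_0+\lambda\Phi_1,
\end{equation}
where
\[
\Phi_0=N-\tfrac{(n-1)p}\sigma,\ \ \Phi_1=\tfrac{g(\sigma)}{p\sigma},\ \
g(\sigma)=(N+p)\sigma^2-(N-p)\bigl(N\sigma-(n-1)p\bigr).
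\]
Consider the convex pentagon
\[
\mathcal D=\bigl\{0\le\alpha\le\tfrac1d-1,\ \ 0\le\lambda\le1,\ \
\lambda\le\tfrac38+\tfrac56\alpha\bigr\}.
\]
On $\mathcal D$ we have $\sigma\ge p$ and $1-d\le y<1$, and the vector field is
smooth. The trajectory $\Gamma$ leaves the vertex $(0,0)$ into $\mathcal D$, in the
direction $\alpha=n(1-d^2)\lambda/(n+2)$. By Nagumo's invariance theorem
\cite{Nag42}, it suffices to show that the vector field does not point outward on any
edge. On $\lambda=0$ we have $\dot\lambda=0$, on $\alpha=0$ we have
$\dot\alpha\ge0$, and on $\alpha=\frac1d-1$ we have
$\dot\alpha=n(\lambda-1)\alpha\le0$. We treat the other two edges in three steps.

\smallskip
\emph{{\bf Step 1}: An estimate for $g$, and the edge $\lambda=1$.}

\smallskip
Write $\sigma=p(1+z)$, so that $z=b^2\alpha/2$. Since $1/p=1-b^2/2$,
\[
\tfrac{g(\sigma)}{Np^2}=\bigl(1+\tfrac1k\bigr)(1+z)^2
-\bigl(1-\tfrac1k\bigr)(kz+2-b^2).
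\]
For $z\ge0$, the right side decreases with $k$. At $k=k_0$ it factors, and so
\[
\tfrac{g(\sigma)}{Np^2}\le\tfrac2{k_0}(b-z)\bigl(b^2+b-1-(2+b)z\bigr).
\]
The last factor is affine in $\alpha$. At $\alpha=\frac34$ it is negative, because it
equals $-\frac18$ times
\[
3b^3-2b^2-8b+8=\bigl(b-\tfrac65\bigr)^2\bigl(3b+\tfrac{26}5\bigr)
+\tfrac4{25}b+\tfrac{64}{125}.
\]
Therefore, for $0\le\alpha\le\frac34$,
\begin{equation}\label{eqn:5.8}
\tfrac{g(\sigma)}{Np^2}\le\tfrac{2b}{k_0}\bigl(1-\tfrac{b\alpha}2\bigr)
(b^2+b-1)\bigl(1-\tfrac43\alpha\bigr).
\end{equation}
In particular, $g\le0$ at $\alpha=\frac34$. At $\alpha=\frac1d-1$ we have
$\sigma=1+nd$. Substituting $p=1+nd^2$ and using \eqref{eqn:5.6}, we get
\[
g(1+nd)=\bigl(2-n(1-2d-d^2)\bigr)(1+nd+nd^2+n^2d)\le0.
\]
As $g$ is convex, $\dot\lambda=\Phi_1\le0$ on the whole edge $\lambda=1$.

\smallskip
\emph{{\bf Step 2}: We have $\Phi\le n(1-\lambda)$ on the edge
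$\lambda=\frac38+\frac56\alpha$, $0\le\alpha\le\frac34$.}

\smallskip
Since $n-\Phi_0=\frac p\sigma(n-2-z)$, the claim is equivalent to
\begin{equation}\label{eqn:5.9}
\lambda\,\tfrac{g(\sigma)}{Np^2}\le(1-\lambda)\tfrac{n-2-z}N.
\end{equation}
From $z\le\frac38b^2$ and $1/N\le(1-b^2/2)/k_0$, we obtain
\[
\tfrac{n-2-z}N=1-\tfrac{3+z}N\ge\tfrac b{k_0}\bigl(2+\tfrac98b+\tfrac3{16}b^3\bigr).
\]
On this edge $1-\frac43\alpha=\frac85(1-\lambda)$. By \eqref{eqn:5.8}, it is
therefore enough to prove
\begin{equation}\label{eqn:5.10}
\tfrac{16}5\lambda\bigl(1-\tfrac{b\alpha}2\bigr)(b^2+b-1)
\le2+\tfrac98b+\tfrac3{16}b^3.
\end{equation}
We may assume that $b^2+b-1>0$. The arithmetic--geometric mean inequality and
$b<\sqrt2$ give
\[
\tfrac{16}5\lambda\bigl(1-\tfrac{b\alpha}2\bigr)
=\tfrac{4b}3\bigl(\tfrac9{20}+\alpha\bigr)\bigl(\tfrac2b-\alpha\bigr)
\le\tfrac4{3b}\bigl(1+\tfrac{9b}{40}\bigr)^2\le\tfrac7{3b}.
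\]
Since $\frac b2+\frac1b\ge\frac75$, the left side of \eqref{eqn:5.10} is at most
$\frac73(b+1-\frac1b)\le\frac72b-\frac{14}{15}$. Finally,
$\frac{19}8b-\frac3{16}b^3$ increases on $[0,\sqrt2]$ up to the value
$2\sqrt2<\frac{44}{15}$. This proves \eqref{eqn:5.10}.

\smallskip
\emph{{\bf Step 3}: We have $\dot\lambda\le\frac56\dot\alpha$ on the same edge.}

\smallskip
By Step 2, \eqref{eqn:5.7} and $1-\lambda=\frac56(\frac34-\alpha)$,
\[
\dot\lambda-\tfrac56\dot\alpha\le\tfrac56n\lambda
\Bigl(d^2(1+\alpha)^2+\tfrac\alpha\lambda-2\alpha-\tfrac14\Bigr).
\]
Here $d^2(1+\alpha)^2\le\frac7{40}(1+\frac{11}4\alpha)\le\frac7{40}+\frac\alpha2$.
The expression in parentheses is thus at most
\[
\frac{24\alpha}{9+20\alpha}-\frac{3\alpha}2-\frac3{40}
=-\frac{30\bigl(\alpha-\frac3{20}\bigr)^2}{9+20\alpha}\le0.
\]
Hence $\Gamma$ stays in the compact set $\mathcal D$, and the lemma follows.
\end{proof}

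\subsection{Completion of the proof of Theorem \ref{thm:1.3}}\label{sect:5.3}~

\vskip1mm
Assertion (1) follows from Proposition \ref{pro:3.1} if $p\ge N$, and from
Proposition \ref{pro:4.2} if $p_n<p<N$.

We next prove (2). If $1<p\le p_n$, then $\Gamma$ exists for all $\tau$ by Lemma
\ref{lem:5.1}, and $q$ stays positive by the second equation of \eqref{eqn:5.3}. The
function $u$ of Section \ref{sect:5.1} is therefore defined on $\mathbb R^n$ and has
the required properties. If $p=1$, we take the paraboloid $u=\frac12r^2-1$.

Now let $0<p<1$. With $S=r^nPvy$, the equations \eqref{eqn:5.1} form the system
\begin{equation}\label{eqn:5.11}
u''=v^{1+\frac Np}P^{n+2}\bigl(\tfrac r{u'}\bigr)^{n-1},\ \
v'=-\tfrac{Su''}{r^{n-1}P^2},\ \ S'=(N-p)r^{n-1}Pv
\end{equation}
for $(u,u',v,S)$, which is regular where $r,u',P,v>0$. Let $[0,r_*)$ be the maximal
interval of the solution \eqref{eqn:5.5}. On it, $u'$, $P$ and $S$ increase and $v$
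decreases, so $P\ge1\ge v$. Since $y(0)>1$, and $\dot y=1-p>0$ wherever $y=1$, we
have $y>1$ throughout. Thus $\frac d{d\tau}\log(vP)=t(1-y)<0$, and $vP\le1$. As
$1+N/p>n+2$, it follows that
\[
u''(u'/r)^{n-1}=v^{1+\frac Np}P^{n+2}\le(vP)^{n+2}\le1,
\]
and hence $u'\le r$. Suppose that $r_*<\infty$. Then $u$, $u'$, $P$ and $S$ are
bounded, and \eqref{eqn:5.11} gives $|v'|\le Cu''\le C'v$ near $r_*$. So $v$ is
bounded away from zero, and the solution extends past $r_*$. This contradiction
proves (2).

Finally, let $1<p\le p_n$ and put $\theta_1=1/(n+2)<\theta$. Since
$h(\partial_\tau,\partial_\tau)=t$ and $\dot f=-ty/\theta$, Lemma \ref{lem:5.1} gives
$|\nabla f|^2=ty^2/\theta^2\le n/\theta^2$. The equation $H_p=0$ says that
$\Delta f-\frac\gamma2|\nabla f|^2=-(N-p)/\theta$. Using \eqref{eqn:2.7} and
$N-p<n$, we conclude that
\[
\tfrac n{\theta_1}\,\rho L_1
=\tfrac n{\theta_1}-\tfrac{N-p}\theta-(\theta-\theta_1)|\nabla f|^2
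>n(\theta-\theta_1)\bigl(\tfrac1{\theta\theta_1}-\tfrac1{\theta^2}\bigr)>0.
\]
This proves (3).\qed

\subsection{Completion of the proof of Corollary \ref{cor:1.2}}\label{sect:5.4}~

\vskip1mm
For $p\le p_n$, the entire graphs of Theorem \ref{thm:1.3} are Euclidean complete. For
$p=N$, the centered ellipsoids are examples. Conversely, if $p>p_n$, then every
Euclidean complete elliptic $p$-extremal hypersurface is compact. Taking $\varphi=1$
in \eqref{eqn:2.6} and using $\Omega_p(cF)=c^{\gamma N}\Omega_p(F)$, we obtain
$\gamma=0$, that is, $p=N$.\qed

\end{document}
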